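\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\setlist{leftmargin=*,itemsep=2pt,topsep=4pt}

\title[Complements for arithmetic threefolds]{Boundedness of complements for threefolds of Fano type in mixed characteristic}
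\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $(X,B)$ be a log canonical threefold pair of Fano type over an excellent local scheme of positive dimension and residue characteristic greater than five. When $-(K_X+B)$ is nef, we construct a monotonic complement whose index is bounded in terms of the coefficient set. The base may have mixed characteristic, and its residue field may be finite or imperfect. In these residue characteristics, this proves Shokurov's conjecture on boundedness of complements for arithmetic threefolds and for excellent three-dimensional klt singularities. We deduce an index theorem and a bound for the denominators of the moduli part of a del Pezzo type fibration. The proof includes boundedness of complements for surfaces of del Pezzo type over every field of characteristic greater than five.
\end{abstract}
\maketitle
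\tableofcontents

\section{Introduction}

Let $X$ be the projective plane over $\Z_p$. The three coordinate lines and the closed fibre form a simple normal crossings divisor $D$ with $K_X+D\sim0$. A complement plays the role of $D$ on a singular scheme with a given boundary. Shokurov conjectured that schemes of Fano type have complements whose index is bounded by the dimension and the coefficients of the boundary \cite{Shokurov}, and Birkar proved this for varieties in characteristic zero \cite[Theorems~1.7 and~1.8]{Birkar}. The minimal model program is now available for excellent threefolds \cite{BMP}, which include models of surfaces over $p$-adic rings. Here we prove the conjecture in that setting.

Fix a set $\Lambda\subset[0,1]$ which satisfies the descending chain condition and whose closure consists of rational numbers. Finite rational sets, the standard set $\{1-1/m\}$ and all hyperstandard sets are examples. A \emph{monotonic $n$-complement} of $(X,B)$ is a divisor $B^+\geq B$ such that $(X,B^+)$ is log canonical and $n(K_X+B^+)$ is principal. A projective morphism $f:X\to Z$ of normal integral schemes is a \emph{contraction} if $f_*\OO_X=\OO_Z$. We call $X$ \emph{of Fano type over $Z$} if there is a klt pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample over $Z$.

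\begin{theorem}[Complements for excellent threefolds]\label{main}
There is an integer $n=n(\Lambda)>0$ for which the following holds. Let $Z$ be the spectrum of an excellent local domain of positive dimension, with a dualizing complex and with residue characteristic $p>5$. Let $X\to Z$ be a contraction with $\dim X=3$, and let $(X,B)$ be a log canonical pair with coefficients in $\Lambda$. Assume that $X$ is of Fano type over $Z$ and that $-(K_X+B)$ is nef over $Z$. Then $(X,B)$ has a monotonic $n$-complement with a log canonical centre in the closed fibre.
\end{theorem}

The index does not depend on $p$, on the residue field or on the ramification of the base. The case $X=Z$ concerns singularities.

\begin{corollary}[Singularities and their indices]\label{cor:local}
Let $X$ be the spectrum of a three-dimensional excellent normal local domain with a dualizing complex and with residue characteristic $p>5$. Assume that $(X,\Gamma)$ is klt for some $\Gamma$. Then every log canonical pair $(X,B)$ with coefficients in $\Lambda$ has a monotonic $n(\Lambda)$-complement for which the closed point is a log canonical centre. If the closed point is already a log canonical centre of $(X,B)$, then $n(\Lambda)(K_X+B)$ is Cartier.
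\end{corollary}

Since the residue field is arbitrary, the theorem also applies at non-closed points of varieties of any dimension. At the points of codimension one of the base of a fibration it gives the next statement. The discriminant $B_Y$ and the moduli part $M_Y$ are recalled in Section~\ref{sec:threefolds}. No condition is imposed on the singularities of the geometric generic fibre.

\begin{corollary}[Denominators of the moduli part]\label{cor:moduli}
Let $Y$ be a normal integral excellent scheme of positive dimension with a dualizing complex, whose points of codimension one have residue characteristic greater than five. Let $f:X\to Y$ be a contraction of relative dimension two with $X$ of Fano type over $Y$. Suppose that $(X,B)$ is log canonical, has coefficients in $\Lambda$ and satisfies $K_X+B\sim_{\Q,Y}0$. With $n=n(\Lambda)$, the moduli part can be chosen so that $nM_Y$ is integral and
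\[
 n(K_X+B)\sim nf^*(K_Y+B_Y+M_Y).
\]
\end{corollary}

The threefold complement is lifted from a surface over the residue field. We therefore need the following result, in which the field is not assumed perfect or infinite.

\begin{theorem}[Surface complements over a field]\label{surface}
There is an integer $n_2(\Lambda)>0$ for which the following holds. Let $X$ be a projective surface of Fano type over a field of characteristic $p>5$. Every log canonical pair $(X,B)$ with coefficients in $\Lambda$ and with $-(K_X+B)$ nef has a monotonic $n_2(\Lambda)$-complement.
\end{theorem}

The closest earlier results are due to Jiang and concern varieties over an algebraically closed field of characteristic $p>5$, with hyperstandard coefficients. In that situation Theorem~\ref{surface} is \cite[Corollary~3.26]{JiangFib}, and Theorem~\ref{main} for $0<\dim Z<3$ is essentially \cite[Theorem~1.3]{JiangFib}. Projective threefolds over algebraically closed fields of large characteristic are treated in \cite[Theorem~1.1]{JiangBound}, which also describes overlapping work of J.~Liu. We know of no earlier boundedness theorem for threefold complements in mixed characteristic. We do not treat residue characteristics two, three and five, or threefolds projective over a field.

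\paragraph{\textbf{How the argument is organized}}
We follow the passage from global to local complements of Prokhorov--Shokurov \cite{PS} and Birkar \cite{Birkar}. Section~\ref{sec:centre} reduces to finitely many coefficients and produces a plt centre $S$ in the closed fibre, using the threshold of the maximal ideal of the base. Log canonicity of auxiliary boundaries is tested one valuation at a time. As a result, Bertini's theorem is needed only for ample divisors.

The obstruction to lifting a complement from $S$ lies in $H^1(X,\OO_X(D-S))$, where $D$ is a nef integral Weil divisor. Over an algebraically closed field, Jiang proves that this group vanishes by running a $(-S)$-MMP in the order of its scaling values \cite[Lemma~4.6 and Theorem~4.7]{JiangFib}. Section~\ref{sec:lifting} carries out that method over an excellent base. We compare the two sides of each step through a single divisor on a common resolution. The last model of the MMP has $S$ as its whole closed fibre, and we use it a second time to prove that the lifted complement is log canonical.

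Section~\ref{sec:surfaces} proves Theorem~\ref{surface} without passing to the algebraic closure, where log canonicity can be lost. If some effective representative of $-(K_X+B)$ makes the pair non-lc, the same lifting argument applies. Otherwise every pluri-anticanonical section of the pair gives a complement, and we only have to find one in bounded degree. Neither generalized pairs nor a canonical bundle formula is used. Section~\ref{sec:threefolds} completes the threefold case.

\section{Preliminaries}

Let $(A,\mm)$ be an excellent local domain with a dualizing complex and residue characteristic $p>5$, and put $Z=\Spec A$. Until Section~\ref{sec:threefolds}, $X\to Z$ is a contraction of one of two kinds:
\begin{enumerate}[label=(\Roman*)]
\item $\dim X=3$ and $\dim Z>0$;
\item $A$ is a field and $1\leq\dim X\leq2$.
\end{enumerate}
All models are projective over $Z$. The words ample, nef, big and semiample, and all minimal model programs, refer to $Z$ unless another base is named. Divisors have rational coefficients. Our terminology for pairs is that of \cite{Kollar}.

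\subsection{Completions and complements}
We write $a(E,X,B)$ for the log discrepancy of a prime divisor $E$ over $X$, and $\{B\}=B-\floor B$. An \emph{lc place} is a divisor of log discrepancy zero. Canonical divisors on birational models are chosen compatibly. From now on, \emph{$n$-complement} means monotonic $n$-complement. It is also an $n'$-complement for each multiple $n'$ of $n$.

A \emph{completion} of $B$ is a divisor $\Omega\geq B$ with $K_X+\Omega\sim_\Q0$. It need not be lc. Write $K_X+\Omega=\frac1m\Div_X(\varphi)$. On any birational model $Y$ the \emph{crepant transform}
\[
 \Omega_Y=\tfrac1m\Div_Y(\varphi)-K_Y
\]
has the same log discrepancies as $\Omega$, and $m(K_Y+\Omega_Y)$ is again principal. If $X\dashrightarrow Y$ is a birational contraction, that is, its inverse contracts no divisor, then $\Omega_Y$ is the pushforward of $\Omega$.

\subsection{Adjunction}
Let $X$ be $\Q$-factorial, let $S$ be a prime divisor with $(X,S)$ lc, and let $T$ be the normalization of $S$. If $S$ has coefficient one in $B$, then
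\[
 (K_X+B)|_T=K_T+B_T,\qquad B_T=\Diff_T(0)+(B-S)|_T.
\]
This is an equality of divisors when $K_X$ has coefficient $-1$ along $S$ and $K_T$ is given by the residue. Let $P$ be a prime divisor on $T$. If $(X,S)$ is not plt at the image of its generic point, then $\coeff_P\Diff_T(0)=1$. Otherwise there is an integer $m\geq1$ such that
\begin{equation}\label{eq:different}
 \coeff_P\Diff_T(0)=1-\tfrac1m,\qquad \coeff_P(D|_T)\in\tfrac1m\Z
\end{equation}
for every integral Weil divisor $D$ not containing $S$. These are statements about excellent surfaces; see \cite[Sections~3.3 and~4.1]{Kollar}. If $(X,B)$ is lc with coefficients in a finite rational set $J$, it follows that $(T,B_T)$ is lc with coefficients in
\begin{equation}\label{eq:derived}
 J'=\{1\}\cup\Bigl\{1-\frac{1-\sum l_ib_i}{m}\leq1 : m\geq1,\ l_i\in\Z_{\geq0},\ b_i\in J\Bigr\}.
\end{equation}
This set is closed, rational and satisfies the descending chain condition (DCC).

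We use two forms of inversion of adjunction. In dimension two, if $B\geq0$ and $(T,B_T)$ is klt, then $(X,B)$ is plt near $S$ \cite[Theorem~5.1]{TanakaMMP}. In dimension three, if $B$ is a boundary with $\floor B=S$ and $(T,B_T)$ is lc, then $(X,B)$ is lc near $S$ \cite[Corollary~10.1]{BMP}.

\subsection{Birational operations}
Projective log resolutions exist by \cite{CP}; see \cite[Section~2]{BMP}. The same section contains a Bertini theorem over local rings with arbitrary residue field. It implies that, given an snc divisor and an ample divisor $H$ on a regular model, there is an effective $H'\sim_\Q H$ with coefficients below one which has no component in common with the snc divisor and has snc union with it. We call $H'$ a \emph{general member}. On a resolution of a $\Q$-factorial $X$ there is an effective exceptional divisor whose negative is relatively ample. Hence an ample class on $X$ has an effective representative which can be added to a given klt or plt pair without creating a new divisor of nonpositive log discrepancy.

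For $\Q$-factorial klt pairs we use the cone theorem, the MMP and the base point free theorem. In case (I) these are \cite[Theorems~G, H and~I]{BMP}. For surfaces they are in \cite{TanakaMMP,TanakaAb}. Some MMP always terminates, and every MMP terminates if the log canonical divisor is pseudo-effective. Suppose $X$ is $\Q$-factorial and of Fano type. A small positive multiple of any divisor $D$ is then $\Q$-linearly equivalent to a klt log canonical divisor, so we can run a $D$-MMP. Nef divisors are semiample, and the cone of curves is generated by finitely many curves.

\begin{lemma}\label{lem:extract}
Let $X$ be of Fano type, and let $(X,B)$ be lc with $-(K_X+B)$ nef. Let $\mathcal E$ be a finite, possibly empty, set of exceptional prime divisors with $a(E,X,B)<1$. There is a birational morphism $Y\to X$, with $Y$ $\Q$-factorial and of Fano type, whose exceptional divisors are exactly the members of $\mathcal E$.
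\end{lemma}
\begin{proof}
Mix $B$ with a small multiple of a klt log Fano boundary. This gives a klt pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample and $a(E,X,\Gamma)<1$ for $E\in\mathcal E$. On a log resolution containing $\mathcal E$, keep the crepant coefficients of $\mathcal E$ and of the nonexceptional divisors, and give the other exceptional divisors coefficients close to one. By the negativity lemma, the MMP over $X$ contracts exactly the latter. On its output the crepant pullback of $(X,\Gamma)$ is an effective klt pair with nef and big negative log canonical divisor. Kodaira's lemma gives Fano type.
\end{proof}

A prime divisor $S$ on a $\Q$-factorial $X$ is called a \emph{plt centre} if there is a plt pair $(X,\Gamma)$ with $\floor\Gamma=S$ and $-(K_X+\Gamma)$ ample. In that case $X$ is of Fano type, and so is the normalization of $S$, by adjunction. Adding a general member of $-(K_X+\Gamma)$ gives a plt completion of $\Gamma$ with floor $S$.

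\begin{lemma}\label{lem:persist}
Let $X\dashrightarrow Y$ be a birational contraction of $\Q$-factorial models. If $X$ is of Fano type, so is $Y$. If $S$ is a plt centre on $X$ which is not contracted, then it is a plt centre on $Y$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be as in the definition of a plt centre. Choose an effective ample divisor $H_Y$ not containing $S$, with strict transform $H_X$. For small $\delta>0$, the pair $(X,\Gamma+\delta H_X)$ is plt and its negative log canonical divisor is ample. Take a plt completion $\Omega$ of it with floor $S$. Then $S$ is the only lc place of the lc pair $(Y,\Omega_Y)$, and $\Omega_Y-\delta H_Y$ is the required boundary. The first assertion has the same proof with $S=0$.
\end{proof}

\subsection{Vanishing and finiteness theorems}
The first two parts below were proved for perfect fields and perfect residue fields in \cite{ABL,BK}. Bhutani removed the perfectness assumption \cite{Bhutani}. The third part is \cite[Theorem~10.4]{Kollar}.

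\begin{theorem}\label{thm:inputvan}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $T$ be a projective surface of Fano type over a field of characteristic $p>5$. If $(T,\Delta)$ is klt, $D$ is an integral Weil divisor and $D-(K_T+\Delta)$ is ample, then $H^i(T,\OO_T(D))=0$ for $i>0$.
\item Let $(V,\Omega)$ be an excellent dlt threefold pair with a dualizing complex, whose closed points have residue characteristic $p>5$. Let $\mu:W\to V$ be a log resolution. Suppose that $L$ is integral and $L\sim_{\Q,V}K_W+\Xi$, where $\Xi\geq0$, $\mu_*\Xi\leq\Omega$ and the exceptional coefficients of $\Xi$ are below one. Then $R^i\mu_*\OO_W(L)=0$ for $i>0$.
\item The conclusion of \textup{(ii)} holds for a resolution of any normal excellent surface, with no condition on $\mu_*\Xi$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:inputfin}
Fix a DCC set $\Sigma\subset[0,1]$ and a number $\epsilon>0$.
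\begin{enumerate}[label=(\roman*)]
\item Let $(V,\Delta)$ range over excellent lc pairs of dimension at most three, with coefficients in $\Sigma$ and no residue characteristic $2,3$ or $5$. The thresholds $\lct(V,\Delta;D)$ of $\Q$-Cartier prime divisors $D$ satisfy the ascending chain condition.
\item Let $(V,\Delta)$ range over projective lc pairs of dimension at most two over fields of characteristic other than $2,3,5$, with $V$ of Fano type, $K_V+\Delta\equiv0$ and coefficients in $\Sigma$. Only finitely many coefficients occur.
\item Let $V$ range over projective $\epsilon$-lc surfaces with $-K_V$ ample over fields of characteristic greater than five. The Picard number of the minimal resolution of $V$ is bounded.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) are \cite[Theorems~1.5 and~1.4]{Waldron}, the latter applied on a dlt modification. For curves, (ii) follows from $\deg\Delta=2$. Part (iii) is proved in \cite[Section~5]{BM}, where it is the estimate leading to boundedness of these surfaces.

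\section{Preparing a plt centre}\label{sec:centre}

Throughout this section $X$ is $\Q$-factorial and of Fano type, $B$ is a boundary and $N=-(K_X+B)$. We enlarge $B$ twice, first to make its coefficient set finite and then to make it contain a plt centre. Both operations can destroy nefness of $N$, so we begin with a weaker condition that they preserve.

\subsection{Admissible pairs}
Call $(X,B)$ \emph{admissible} if, for each prime divisor $E$ over $X$, there is a completion $\Omega$ of $B$ with $a(E,X,\Omega)\geq0$. The completion may depend on $E$.

\begin{lemma}\label{lem:admissible}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item An admissible pair is lc. An lc pair with $N$ nef is admissible.
\item Let $X\dashrightarrow Y$ be a sequence of steps of an $N$-MMP, and let $B_Y$ be the pushforward of $B$. Crepant transform is a bijection between the completions of $B$ and those of $B_Y$. In particular, admissibility and existence of an $n$-complement hold for $(X,B)$ if and only if they hold for $(Y,B_Y)$.
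\item If $(X,B)$ is admissible, the $N$-MMP ends with a nef model and contracts no component of $\floor B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (i) holds because $\Omega\geq B$. If $N$ is nef, it is semiample, so it has an effective representative missing the generic point of the centre of $E$. This proves the second.

On a common resolution with morphisms $u$ to $X$ and $v$ to $Y$, we have $u^*N=v^*N_Y+F$. Here $F$ is effective and $v$-exceptional, and it contains the strict transform of every contracted divisor. The pushforward of a completion is a completion. Conversely, the crepant transform of a completion $B_Y+G$ is $B+u_*(v^*G+F)\geq B$. This proves (ii). The formula also shows that every completion exceeds $B$ along every contracted divisor. For an admissible pair, such a divisor cannot lie in $\floor B$. Finally $N$ has an effective representative, so the MMP cannot end in a Mori fibre space.
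\end{proof}

\subsection{Reduction to finitely many coefficients}
The next lemma is a variant of \cite[Proposition~2.50]{Birkar}. For coefficient sets of the present generality in characteristic zero, compare \cite{FM}.

\begin{lemma}\label{lem:round}
For each DCC set $I\subset[0,1]$ there is $0<\eta(I)<1$ with the following property in both cases \textup{(I)} and \textup{(II)}. If $(X,B)$ is admissible, $\Theta\geq B$ has coefficients in $I$, and the coefficients of $\Theta-B$ are at most $\eta(I)$, then $(X,\Theta)$ is admissible.
\end{lemma}
\begin{proof}
Suppose there are counterexamples $(X_i,B_i,\Theta_i)$ in which the coefficients of $\Theta_i-B_i$ tend uniformly to zero.

We first consider arbitrary boundaries $B_i\leq\Delta_i\leq\Theta_i$. Pick a component for each of infinitely many $i$, with coefficient $c_i$ in $\Delta_i$ and $\lambda_i$ in $\Theta_i$. Along a subsequence $\lambda_i$ is nondecreasing with limit $\lambda$. Then $c_i\leq\lambda$ and $c_i\to\lambda$. This has two consequences. The coefficients of all the $\Delta_i$ form a DCC set. Moreover, if $c_i<\lambda_i$ for all $i$, then $c_i$ has a strictly increasing subsequence.

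Run a $-(K_{X_i}+\Theta_i)$-MMP and replace $X_i$ by its last birational model. The pair $(X_i,B_i)$ remains admissible, since completions push forward. By Lemma~\ref{lem:admissible}(ii), $(X_i,\Theta_i)$ remains inadmissible.

If $(X_i,\Theta_i)$ is not lc, raise the coefficients of $B_i$ towards those of $\Theta_i$ one at a time. We reach an lc boundary $\Delta_i$ and a component $D_i$ whose coefficient satisfies
\[
 c_i=\lct(X_i,\Delta_i-c_iD_i;D_i)<\lambda_i.
\]
By Theorem~\ref{thm:inputfin}(i) this occurs for only finitely many $i$. So we may assume that every $(X_i,\Theta_i)$ is lc.

Its negative log canonical divisor is not nef, by Lemma~\ref{lem:admissible}(i). The MMP has therefore ended with a Mori fibre space $X_i\to Y_i$ over which $K_{X_i}+\Theta_i$ is ample. The divisor $-(K_{X_i}+B_i)$ has an effective representative, so it is nef over $Y_i$. Hence, for some $0\leq s_i<1$, the lc boundary $\Delta_i=B_i+s_i(\Theta_i-B_i)$ satisfies $K_{X_i}+\Delta_i\equiv_{Y_i}0$. Some component of $\Theta_i-B_i$ is ample over $Y_i$ and thus horizontal, and it has $c_i<\lambda_i$. The generic fibre is of Fano type. Its dimension is at most two, because $Y_i$ dominates $Z$. This contradicts Theorem~\ref{thm:inputfin}(ii).
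\end{proof}

\begin{corollary}\label{cor:finite}
There is a finite rational set $J=J(\Lambda)$ containing $1$ with the following property. Let $(X,B)$ be lc with coefficients in $\Lambda$ and $N$ nef. There is an lc pair $(Y,\Theta)$ on a $\Q$-factorial birational model of Fano type, with coefficients in $J$ and $-(K_Y+\Theta)$ nef, such that the crepant transform of any $n$-complement of $(Y,\Theta)$ is an $n$-complement of $(X,B)$.
\end{corollary}
\begin{proof}
The set $I=\overline\Lambda\cup\{0,1\}$ is closed, rational and DCC. Put $\eta=\eta(I)$, and let $J$ consist of the maxima of the nonempty sets $I\cap[j\eta,(j+1)\eta]$, $j\in\Z$. Raise each nonzero coefficient of $B$ by at most $\eta$ to an element of $J$. The new pair is admissible by Lemma~\ref{lem:round}. Take its nef model and apply Lemma~\ref{lem:admissible}.
\end{proof}

\subsection{A centre computing a threshold}
We now break ties among the divisors computing a threshold. In the applications $F$ will be the pullback of an effective representative of $N$, or the divisor cut out by $\mm$.

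\begin{proposition}\label{prop:centre}
Let $\dim X\geq2$, and let $(X,B)$ be lc with $N$ nef and coefficients in a set $J$ containing $1$. Let $\mu:W\to X$ be a resolution and $F$ a nonzero effective divisor on $W$. Put
\[
 t=\min\Bigl\{\frac{a(E,X,B)}{\ord_EF}:\ord_EF>0\Bigr\}.
\]
Assume that, for some $t'>t$, the divisor $\mu^*N-cF$ is semiample for all rational $c\in[0,t']$. Then there is an lc pair $(Y,\Theta)$ on a $\Q$-factorial birational model such that
\begin{enumerate}[label=(\alph*)]
\item $\Theta$ has coefficients in $J$ and $-(K_Y+\Theta)$ is nef;
\item $\floor\Theta$ contains a plt centre $S$ with $\ord_SF>0$;
\item the crepant transform of any $n$-complement of $(Y,\Theta)$ is an $n$-complement of $(X,B)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. A log Fano pair with one lc place.} Let $\Gamma_0$ be a klt log Fano boundary on $X$. After replacing $W$, the exceptional divisors, $F$ and the strict transforms of $B$ and $\Gamma_0$ have snc union. Write $K_W+B_W=\mu^*(K_X+B)$. Add a small effective exceptional divisor with relatively ample negative to the crepant pullback of $\Gamma_0$. We obtain $\Delta_0$ with coefficients below one, $\mu_*\Delta_0=\Gamma_0$ and $-(K_W+\Delta_0)$ ample.

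For small rational $\epsilon>0$, let $c$ be the largest number for which
\[
 \Delta=(1-\epsilon)B_W+\epsilon\Delta_0+cF
\]
has coefficients at most one. Then $c$ is positive and rational, and $c\to t$ as $\epsilon\to0$. For small $\epsilon$, each coefficient-one component of $\Delta$ lies in $F$ and has coefficient one in $B_W+tF$. Moreover
\[
 -(K_W+\Delta)=(1-\epsilon)\Bigl(\mu^*N-\frac{c}{1-\epsilon}F\Bigr)-\epsilon(K_W+\Delta_0)
\]
is ample. Keep one coefficient-one component $S$ and lower the others slightly, preserving ampleness and effectivity of $\mu_*\Delta$. Choose an ample $H$ on $X$ so small that $-(K_W+\Delta)-\mu^*H$ is ample, and let $H'$ be a general member of the latter. For $\Gamma=\mu_*(\Delta+H')$ we have
\[
 \mu^*(K_X+\Gamma)=K_W+\Delta+H'\sim_\Q-\mu^*H.
\]
Thus $(X,\Gamma)$ is lc, $-(K_X+\Gamma)$ is ample, and $S$ is the only lc place.

\emph{Step 2. Extraction.} If $S$ is a divisor on $X$, it is a plt centre on $X_1=X$. Otherwise extract it by $X_1\to X$, using Lemma~\ref{lem:extract}. Since $X$ is klt, $\ord_S\Gamma>0$. The strict transform $\widetilde\Gamma\equiv_X-\ord_S(\Gamma)S$ is therefore ample over $X$. For small $\delta>0$, the boundary $S+(1-\delta)\widetilde\Gamma$ shows that $S$ is a plt centre on $X_1$.

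\emph{Step 3. The enlarged boundary.} Let $\Theta_1$ be the strict transform of $B$ on $X_1$, with the coefficient of $S$ replaced by one. Given a prime divisor $E$ over $X$, choose an effective $M\sim_\Q\mu^*N-tF$ missing the generic point of the centre of $E$ on $W$. The divisor $B_W+tF+M$ is $\Q$-linearly equivalent to $-K_W$ and has nonnegative log discrepancy at $E$. Every prime divisor on $X_1$ appears on $W$, so its crepant transform on $X_1$ is a completion of $\Theta_1$. Hence $(X_1,\Theta_1)$ is admissible. Let $(Y,\Theta)$ be its nef model. By Lemma~\ref{lem:admissible}, $S$ survives and (a) and (c) hold. Lemma~\ref{lem:persist} gives (b).
\end{proof}

\section{Lifting from a plt centre}\label{sec:lifting}

In this section $X$ is $\Q$-factorial of dimension two or three, and $S$ is a plt centre. In dimension three we assume that $S$ lies in the closed fibre. Fix a plt boundary $\Omega$ with
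\[
 \floor\Omega=S,\qquad K_X+\Omega\sim_\Q0.
\]
We keep the letter $S$ for its transforms on contracted models. We first express the cohomology of divisorial sheaves on a resolution, then prove the vanishing theorem, and finally lift complements.

\subsection{Rounding on a resolution}
Let $X\dashrightarrow V$ be a birational contraction to a $\Q$-factorial model which does not contract $S$. Let $\mu:W\to V$ be a log resolution of $(V,\Omega_V)$, and write $\Omega_W=S_W+\Omega'$, where $S_W$ is the strict transform of $S$. The coefficients of $\Omega'$ are below one. For a divisor $P$ on $W$ put
\begin{equation}\label{eq:L}
 L(P)=\ceil{P-\Omega'}\sim_\Q K_W+S_W+\{\Omega'-P\}+P.
\end{equation}
This is a form of the Fujita transform used in \cite{BK}. It depends only on $W$ and $P$, and not on $V$.

\begin{lemma}\label{lem:push}
Let $D$ be an integral Weil divisor on $V$, let $0\leq a<1$ be rational, and put $P=\mu^*(D-aS)$. Then
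\begin{equation}\label{eq:push1}
 R\mu_*\OO_W(L(P)-S_W)=\OO_V(D-S).
\end{equation}
If $a=0$, we also have
\begin{equation}\label{eq:push2}
 R\mu_*\OO_W(L(P))=\OO_V(D).
\end{equation}
\end{lemma}
\begin{proof}
The divisor $\Xi=\{\Omega'-P\}$ has $\mu_*\Xi=\Omega_V-(1-a)S$. By \eqref{eq:L}, parts (ii) and (iii) of Theorem~\ref{thm:inputvan} apply with $\Xi$, and with $S_W+\Xi$ when $a=0$. So the higher direct images vanish.

We have $\mu_*L(P)=D$, which gives the inclusions of the direct images in the right-hand sides. Conversely, a local section $\varphi$ of either right-hand side satisfies $\Div(\varphi)+P\geq0$. As the coefficients of $\Omega'$ are below one, $L(P)\geq\floor P$. Thus $\varphi$ satisfies the required inequality along every exceptional divisor. Along the other divisors it does so by assumption.
\end{proof}

\begin{lemma}\label{lem:surject}
Suppose $\dim V=3$, and let $D$ be a nef integral Weil divisor on $V$. The natural map
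\[
 H^1(V,\OO_V(D-S))\longrightarrow H^1(V,\OO_V(D))
\]
is surjective.
\end{lemma}
\begin{proof}
We may assume that $D$ does not contain $S$. Let $T$ be the normalization of $S\subset V$, let $\psi:S_W\to T$ be the induced morphism, and put $D_T=D|_T$. By Lemma~\ref{lem:push} and the restriction sequence on $W$, it suffices to show that $M=L(\mu^*D)|_{S_W}$ has no first cohomology.

The fractional part $\Xi=\{\Omega'-\mu^*D\}$ does not contain $S_W$ and has snc union with it. Rounding therefore commutes with restriction, and
\[
 M=\ceil{\psi^*D_T-\Omega'|_{S_W}}\sim_\Q K_{S_W}+\Xi|_{S_W}+\psi^*D_T.
\]
Theorem~\ref{thm:inputvan}(iii) gives $R^1\psi_*\OO_{S_W}(M)=0$.

The pushforward of $\Omega'|_{S_W}$ is the different of $\Omega_V$. At a prime divisor of $T$, \eqref{eq:different} shows that its coefficient lies in $[1-1/m,1)$, while that of $D_T$ lies in $\frac1m\Z$. Hence $\psi_*M=\floor{D_T}$. Since also $M\geq\floor{\psi^*D_T}$, we get
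\[
 \psi_*\OO_{S_W}(M)=\OO_T(\floor{D_T}).
\]

By Lemma~\ref{lem:persist}, $S$ is a plt centre on $V$. Adjunction gives a klt pair $(T,\Gamma_T)$ with $-(K_T+\Gamma_T)$ ample, and $T$ is projective over $A/\mm$. By \eqref{eq:different}, $\{D_T\}\leq\Diff_T(0)\leq\Gamma_T$. A klt surface is $\Q$-factorial, so $(T,\Gamma_T-\{D_T\})$ is a klt pair, and
\[
 \floor{D_T}-(K_T+\Gamma_T-\{D_T\})=D_T-(K_T+\Gamma_T)
\]
is ample. Theorem~\ref{thm:inputvan}(i) and the Leray spectral sequence finish the proof.
\end{proof}

\subsection{Vanishing over an excellent base}
The next two results extend \cite[Lemma~4.6 and Theorem~4.7]{JiangFib} to our base, in the degree that we need. The treatment of the last model by formal functions goes back to \cite{HW}; see also \cite[Proposition~7]{BK}.

\begin{lemma}\label{lem:ordered}
Suppose $\dim X=3$, and let $D$ be a nef divisor. There are a $(-S)$-MMP
\[
 X=V_0\dashrightarrow V_1\dashrightarrow\cdots\dashrightarrow V_l
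\]
which does not contract $S$, and rational numbers $0=r_0\leq r_1\leq\cdots\leq r_l$, with the following properties, where $r_{l+1}=\infty$.
\begin{enumerate}[label=(\alph*)]
\item The transform of $D-rS$ on $V_i$ is nef for $r\in[r_i,r_{i+1}]$.
\item For $i<l$, the transforms of $D-r_{i+1}S$ on $V_i$ and $V_{i+1}$ have the same pullback to a common resolution.
\item The closed fibre of $V_l$ has support $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\neq u\in\mm$ write $\Div(u)=mS+G$, where $m>0$ and $G\geq0$ does not contain $S$. Then
\[
 K_X+\Omega-\tfrac12S\sim_\Q-\tfrac12S\sim_\Q\tfrac1{2m}G.
\]
Thus a $(-S)$-MMP is an MMP for a pseudo-effective klt pair. Any such program terminates, and it contracts only components of $G$.

Suppose $V_i$ and $r_i$ have been constructed, with $D-r_iS$ nef. If $-S$ is nef, stop. Otherwise let $r_{i+1}\geq r_i$ be the largest $r$ for which $D-rS$ is nef. The cone of curves is generated by finitely many curves. Hence $r_{i+1}$ is rational, and some extremal ray $R$ has $S\cdot R>0$ and $(D-r_{i+1}S)\cdot R=0$. Its contraction or flip is $V_{i+1}$. The negativity lemma gives (b), so $D-r_{i+1}S$ remains nef. This proves (a) and (b).

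The closed fibre of $V_l$ is connected. If it were larger than $S$, it would contain a curve meeting $S$ and not contained in it. This is impossible since $-S$ is nef.
\end{proof}

\begin{theorem}\label{thm:vanishing}
For every nef integral Weil divisor $D$ on $X$,
\[
 H^1(X,\OO_X(D-S))=0.
\]
\end{theorem}
\begin{proof}
In dimension two, apply Theorem~\ref{thm:inputvan}(i) to the klt pair $(X,\Gamma-S)$, where $\Gamma$ defines the plt centre. In dimension three use Lemma~\ref{lem:ordered}, and put
\[
 H_{i,j}=H^1(V_i,\OO_{V_i}(D-jS))\qquad(j\geq1).
\]

\emph{Step 1. Crossing one step.} We claim that
\begin{equation}\label{eq:wall}
 H_{i,j}\simeq H_{i+1,j}\qquad\text{if } j-1\leq r_{i+1}\leq j.
\end{equation}
Take a common log resolution $W$ of the two models with their transforms of $\Omega$, and let $P$ be the common pullback of $D-r_{i+1}S$. If $r_{i+1}<j$, apply \eqref{eq:push1} on both models to $D-(j-1)S$, with $a=r_{i+1}-j+1$. It identifies both groups with $H^1(W,\OO_W(L(P)-S_W))$. If $r_{i+1}=j$, then \eqref{eq:push2} identifies both with $H^1(W,\OO_W(L(P)))$.

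\emph{Step 2. Crossing an integer.} For fixed $j$, the indices $i$ for which $[r_i,r_{i+1}]$ meets $[j-1,j]$ are consecutive. By \eqref{eq:wall}, the corresponding groups $H_{i,j}$ are all isomorphic to one group $H_j$. In particular $H_1\simeq H^1(X,\OO_X(D-S))$. Choose $i$ with $j\in[r_i,r_{i+1}]$. This index computes both $H_j$ and $H_{j+1}$, and $D-jS$ is nef on $V_i$. Lemma~\ref{lem:surject} gives a surjection $H_{j+1}\to H_j$. It now suffices to prove $H_{l,j}=0$ for one integer $j>r_l$.

\emph{Step 3. The last model.} Put $\mathcal F=\OO_{V_l}(D-jS)$. By Lemma~\ref{lem:surject}, the natural map $H_{l,j+k}\to H_{l,j}$ is surjective for every $k\geq0$. Fix $e\geq1$. Since $S$ is the support of the closed fibre, a sufficiently large Cartier multiple $kS$ satisfies $\mathcal F(-kS)\subset\mm^e\mathcal F$. It follows that
\[
 H^1(V_l,\mathcal F)\longrightarrow H^1(V_l,\mathcal F/\mm^e\mathcal F)
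\]
is zero for every $e$. By the theorem on formal functions, the finite $A$-module $H^1(V_l,\mathcal F)$ maps to zero in its completion. Hence it vanishes.
\end{proof}

\subsection{Lifting a complement}

\begin{proposition}\label{prop:lift}
Let $(X,B)$ be lc with $S\subset\floor B$ and $N=-(K_X+B)$ nef. Let $T$ be the normalization of $S$. If $nB$ is integral and $(T,B_T)$ has an $n$-complement $B_T^+$, then $(X,B)$ has an $n$-complement whose different on $T$ is $B_T^+$.
\end{proposition}
\begin{proof}
Choose $K_X$ with coefficient $-1$ along $S$, so that $N$ does not contain $S$. Write $n(K_T+B_T^+)=\Div(h)$. Then
\[
 \Div(h)+nN|_T=n(B_T^+-B_T)\geq0.
\]
Take $V=X$ and $P=\mu^*(nN)$ in \eqref{eq:L}. As in the proof of Lemma~\ref{lem:surject}, $L(P)|_{S_W}\geq\floor{P|_{S_W}}$. Thus $h$ is a section of $L(P)|_{S_W}$. By Lemma~\ref{lem:push} and Theorem~\ref{thm:vanishing},
\[
 H^1(W,\OO_W(L(P)-S_W))=H^1(X,\OO_X(nN-S))=0.
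\]
So $h$ is the restriction of some $g\in H^0(W,\OO_W(L(P)))=H^0(X,\OO_X(nN))$. Put
\[
 B^+=B+N+\tfrac1n\Div(g).
\]
Then $B^+\geq B$, $n(K_X+B^+)=\Div(g)$, the coefficient of $S$ is one, and the different is $B_T^+$. It remains to prove that $(X,B^+)$ is lc. Let $0<\lambda<1$ be rational.

In dimension two put $\Delta=(1-\lambda)B^++\lambda\Gamma$, where $\Gamma$ defines the plt centre. Its different is klt, so $(X,\Delta)$ is plt near $S$. As $-(K_X+\Delta)$ is ample, the non-klt locus is connected \cite[Theorem~5.2]{TanakaMMP}. It therefore equals $S$, and $(X,\Delta)$ is lc.

In dimension three put $\Delta=(1-\lambda)B^++\lambda\Omega$, so that $K_X+\Delta\sim_\Q0$ and the different is again klt. Let $V$ be the last model of Lemma~\ref{lem:ordered}, applied with $D=0$. The pushforward $\Delta_V$ is crepant to $\Delta$. Restricting to the transform of $S$ on a common resolution shows that the two differents are crepant to each other. Hence the different of $\Delta_V$ is klt. Every other component of $\Delta_V$ meets the closed fibre $S$, so its coefficient is below one by \eqref{eq:different}. By inversion of adjunction, $(V,\Delta_V)$ is lc near the closed fibre, and therefore everywhere. Thus $(X,\Delta)$ is lc.

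In both cases we conclude by letting $\lambda$ tend to zero.
\end{proof}

The preceding results give the inductive step. We say that \emph{complements are bounded in dimension $d$ over fields} if the statement of Theorem~\ref{surface} holds in dimension $d$ for every $\Lambda$.

\begin{corollary}\label{cor:step}
Let $d\in\{2,3\}$, and suppose that complements are bounded in dimension $d-1$ over fields. For each finite rational set $J$ containing $1$ there is an integer $n$ with the following property. If $(X,B)$ and $F$ satisfy the hypotheses of Proposition~\ref{prop:centre} with $\dim X=d$, and $F$ is supported in the closed fibre, then $(X,B)$ has an $n$-complement with an lc place $S$ such that $\ord_SF>0$.
\end{corollary}
\begin{proof}
Take $(Y,\Theta)$ and $S$ from Proposition~\ref{prop:centre}. Then $S$ lies in the closed fibre. Its normalization $T$ is of Fano type over the field $H^0(T,\OO_T)$. The pair $(T,\Theta_T)$ is lc, has nef negative log canonical divisor, and has coefficients in the set $J'$ of \eqref{eq:derived}. It has an $n$-complement with $n$ depending only on $J$, and we may assume $nJ\subset\Z$. Apply Proposition~\ref{prop:lift} and take the crepant transform on $X$.
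\end{proof}

\section{Surface complements over a field}\label{sec:surfaces}

We now work in case (II), over a field $k=H^0(X,\OO_X)$ of characteristic $p>5$. After treating curves, we prove two effective nonvanishing lemmas. Together with Corollary~\ref{cor:step} they cover all surface pairs.

\subsection{Curves}

\begin{lemma}\label{lem:curve}
Complements are bounded in dimension one over fields.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:finite} we may assume that the coefficients of $B$ lie in a finite rational set $J$. The regular curve $X$ has $\deg K_X<0$, so it has genus zero and $\deg K_X=-2$. By Riemann--Roch, integral divisors of degree zero are principal and $h^0(X,\OO_X(-K_X))=3$. In particular there is a finite morphism $X\to\PP^1_k$ of degree at most two.

Since $\deg B\leq2$, the number $s$ of components of $B$ is bounded in terms of $J$. The line $\PP^1_k$ has at least $s+2$ closed points of degree at most $s+2$: take rational points if $k$ is infinite, and one point of each degree if $k$ is finite. So there are distinct closed points $P_1,P_2\notin\Supp B$ of degree at most $2s+4$. Put
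\[
 B^+=B+\sum_{i=1}^2\frac{2-\deg B}{2\deg P_i}\,P_i.
\]
This is a boundary of degree two with bounded denominators, and hence a complement of bounded index.
\end{proof}

\subsection{Effective nonvanishing}

\begin{lemma}\label{lem:eps}
For each $\epsilon>0$ there is an integer $q(\epsilon)>0$ with the following property. Let $X$ be a surface of Fano type admitting an $\epsilon$-lc pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef. Then $|q(\epsilon)D|\neq\varnothing$ for every nef integral Weil divisor $D$.
\end{lemma}
\begin{proof}
The hypotheses are preserved by separable algebraic extensions of $k$, and the conclusion descends. We may thus assume that $k$ is separably closed. Let $\pi:Y\to X$ be the minimal resolution, with exceptional curves $E_1,\dots,E_s$. We first bound $s$.

Let $\sigma:X\to X_0$ be the ample model of $-K_X$, so that $K_X\leq\sigma^*K_{X_0}$. For any $E$ over $X$, semiampleness gives a completion $\Omega$ of $\Delta$ with $a(E,X,\Omega)=a(E,X,\Delta)$. Pushing it forward shows that $a(E,X_0,0)\geq\epsilon$. By Theorem~\ref{thm:inputfin}(iii), the minimal resolution $Y_0\to X_0$ has a bounded number of exceptional curves.

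The singularities of $X_0$ are rational, and an integral conic over a separably closed field of odd characteristic is smooth. So these curves form an snc divisor whose dual graph is a forest. A divisor which is exceptional over $Y_0$ and has $a(E,X_0,0)\leq1$ is obtained by repeatedly blowing up crossings. Over a given crossing it is determined by two positive integers $u,v$, and its log discrepancy is $ua_1+va_2$ with $a_1,a_2\geq\epsilon$. There are at most $\epsilon^{-2}$ such divisors over each crossing. Since $a(E_i,X_0,0)\leq a(E_i,X,0)\leq1$, this bounds $s$.

Put $d_i=h^0(E_i,\OO_{E_i})$. The degree of any line bundle on $E_i$ is divisible by $d_i$. The coefficients of $\pi^*K_X-K_Y$ lie in $[0,1-\epsilon]$, so
\[
 0=\pi^*K_X\cdot E_i\geq(K_Y+(1-\epsilon)E_i)\cdot E_i=-2d_i-\epsilon E_i^2.
\]
Hadamard's inequality for the definite matrix $(E_i\cdot E_j)$ now bounds the absolute value of the determinant of the integral matrix $(E_i\cdot E_j/d_i)$ by $(2/\epsilon)^s$. By Cramer's rule, $L=q\pi^*D$ is integral for some $q$ depending only on $\epsilon$.

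The divisor $-K_Y$ is big and $L$ is nef, so $H^2(Y,\OO_Y(L))=0$ by duality. Rationality of the singularities and Theorem~\ref{thm:inputvan}(i) give $\chi(\OO_Y)=\chi(\OO_X)=1$. Therefore
\[
 h^0(Y,\OO_Y(L))\geq1+\tfrac12L\cdot(L-K_Y)\geq1.\qedhere
\]
\end{proof}

The second lemma takes a norm from a horizontal curve, as in the index computation of \cite[Lemma~3.10]{JiangFib}.

\begin{lemma}\label{lem:norm}
For each finite rational set $J$ there is an integer $q(J)>0$ with the following property. Let $(X,B)$ be an lc pair on a surface of Fano type, with coefficients in $J$ and $N=-(K_X+B)$ nef. Suppose that $g:X\to C$ is a contraction to a curve, that $N\equiv_C0$, and that a component $S$ of $\floor B$ dominates $C$. Then $q(J)N$ is integral and $|q(J)N|\neq\varnothing$.
\end{lemma}
\begin{proof}
Choose $K_X$ so that $N$ does not contain $S$, and let $T$ be the normalization of $S$. We have $\deg(K_T+B_T)\leq0$. If $\deg K_T<0$, apply Lemma~\ref{lem:curve} with the set \eqref{eq:derived}. Otherwise $T$ has genus one, $B_T=0$ and $K_T\sim0$. In either case there are a bounded $n$ with $nJ\subset\Z$ and a function $h$ on $T$ such that
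\[
 \Div(h)+nN|_T\geq0.
\]

The generic fibre of $g$ has genus zero, and $B$ has degree two on it. Hence $\gamma:T\to C$ has degree $d\leq2$, and $nN$ is principal on the generic fibre. Choose $\varphi$ such that $nN+\Div(\varphi)$ is vertical. It is numerically trivial over $C$, so by Zariski's lemma it equals $g^*Q$ for a $\Q$-divisor $Q$ on $C$. The function $\varphi$ is a unit at the generic point of $S$. For $h'=h/\varphi|_T$ we obtain $\Div(h')+\gamma^*Q\geq0$. Pushing forward gives
\[
 \Div(\Nm h')+dQ\geq0.
\]
The pullback of this divisor to $X$ is a member of $|dnN|$. Take $q(J)=2n$.
\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem~\ref{surface}]
Surfaces of Fano type are $\Q$-factorial. By Corollary~\ref{cor:finite}, we may assume that the coefficients of $B$ lie in a finite rational set $J$ containing $1$. Put $N=-(K_X+B)$, and let $\eta=\eta(J)$ be given by Lemma~\ref{lem:round}.

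\emph{Step 1. Reduction to nonvanishing.} Suppose that some completion $B+G$ is not lc. Then $\lct(X,B;G)<1$. The hypotheses of Proposition~\ref{prop:centre} hold with $F=\mu^*G$ and $t'=1$. Lemma~\ref{lem:curve} and Corollary~\ref{cor:step} give a complement of bounded index.

If every completion is lc, any $G\in|nN|$ with $nJ\subset\Z$ gives the $n$-complement $B+G/n$. It then suffices to show that $|nN|\neq\varnothing$ for a bounded $n$. When $(X,B)$ is $\eta$-lc, this follows from Lemma~\ref{lem:eps}.

\emph{Step 2. Creating a floor.} Suppose $a(E,X,B)<\eta$ for some $E$. Extract $E$ if it is exceptional, and raise its crepant coefficient to one. The resulting pair is admissible by Lemma~\ref{lem:round}. By Lemma~\ref{lem:admissible} we may replace $(X,B)$ by its nef model, on which $E$ survives. Thus we may assume $\floor B\neq0$. Applying Step~1 again, we may also assume that every completion is lc.

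No effective representative of $N$ can then contain a component of $\floor B$. In particular $N$ is not big. If $N\not\equiv0$, it is $\Q$-linearly equivalent to the pullback of an ample divisor under a contraction to a curve. For the same reason every component of $\floor B$ is horizontal, and Lemma~\ref{lem:norm} applies.

\emph{Step 3. The numerically trivial case.} We are left with $N\sim_\Q0$ and $\floor B\neq0$. We must bound the order of $K_X+B$, which is unchanged by crepant transform.

There is no divisor $E$ with $0<a(E,X,B)<\eta$. Indeed, raising its coefficient as in Step~2 would give an admissible pair whose negative log canonical divisor is $\Q$-linearly equivalent to a negative multiple of $E$.

Use Lemma~\ref{lem:extract} to extract all lc places appearing on a log resolution. Every lc centre then lies in $\floor B$, so $(X,\{B\})$ is klt. Only finitely many exceptional divisors have $a(E,X,\{B\})<\eta$, and by the preceding paragraph they are lc places of $(X,B)$. Extract them by $h:X_1\to X$, and let $B_1$ be the crepant transform of $B$. Its coefficients lie in $J$, those of $\{B_1\}$ are at most $1-\eta$, and
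\[
 K_{X_1}+\{B_1\}\leq h^*(K_X+\{B\}).
\]
Hence $(X_1,\{B_1\})$ is $\eta$-lc.

Run an MMP for $K_{X_1}+\{B_1\}\sim_\Q-\floor{B_1}$. It ends with a Mori fibre space $X_2\to C$. The pair $(X_2,B_2)$ is crepant to $(X,B)$, the pair $(X_2,\{B_2\})$ is $\eta$-lc, and $\floor{B_2}$ is ample over $C$. If $C$ is a point, apply Lemma~\ref{lem:eps} with $\Delta=\{B_2\}$. If $C$ is a curve, apply Lemma~\ref{lem:norm}. In both cases a bounded multiple of $-(K_{X_2}+B_2)$ has a section. Being numerically trivial, that multiple is principal.

The integer $n_2(\Lambda)$ is a common multiple of the finitely many indices obtained in these steps.
\end{proof}

\section{Threefold complements and applications}\label{sec:threefolds}

In case (I) the maximal ideal of the base always supplies a threshold, so no nonvanishing argument is needed. The two applications use the log canonical centre that it produces in the closed fibre.

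\subsection{Complements and local indices}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{lem:extract} with $\mathcal E=\varnothing$ gives a small $\Q$-factorial model of Fano type. Complements push forward crepantly from it. By Corollary~\ref{cor:finite} we may therefore assume that $X$ is $\Q$-factorial and that the coefficients of $B$ lie in the finite set $J(\Lambda)$.

Choose a resolution $\mu:W\to X$ with $\mm\OO_W=\OO_W(-F)$. Since $\dim Z>0$, the divisor $F$ is defined, nonzero and supported in the closed fibre. The sheaf $\OO_W(-F)$ is globally generated, and $N=-(K_X+B)$ is semiample. Hence $\mu^*N-cF$ is semiample for every rational $c\geq0$. Theorem~\ref{surface} and Corollary~\ref{cor:step} give a complement whose index depends only on $\Lambda$. It has an lc place $S$ with $\ord_SF>0$, and the centre of $S$ lies in the closed fibre.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
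Apply Theorem~\ref{main} to the identity of $X$, and let $B^+$ be the complement. The divisor $B^+-B$ is effective and $\Q$-Cartier. If it is nonzero, it passes through the closed point, so it has positive order along every divisor centred there. When such a divisor is an lc place of $(X,B)$, log canonicity forces $B^+=B$.
\end{proof}

\subsection{The moduli part}
Let $f:X\to Y$ be as in Corollary~\ref{cor:moduli}. For a prime divisor $P\subset Y$, let $t_P$ be the log canonical threshold of $f^*P$ with respect to $(X,B)$ over the generic point of $P$. Given $L$ with $K_X+B\sim_\Q f^*L$, one puts
\[
 B_Y=\sum_P(1-t_P)P,\qquad M_Y=L-K_Y-B_Y.
\]

\begin{proof}[Proof of Corollary~\ref{cor:moduli}]
Fix $P$ and apply Theorem~\ref{main} over the discrete valuation ring $\OO_{Y,P}$. The increment $B^+-B$ is effective and $\Q$-linearly trivial. A multiple of it is thus the divisor of an element of $\OO_{Y,P}$, and $B^+-B=sf^*P$ for some $s\geq0$. The complement is lc and has an lc centre in the closed fibre, so $s=t_P$. Consequently
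\begin{equation}\label{eq:fibre}
 n(K_X+B+t_Pf^*P)=\Div(\varphi_P)\quad\text{over }\Spec\OO_{Y,P}
\end{equation}
for some $\varphi_P\in K(X)^*$.

Let $\varphi$ be one of the functions $\varphi_P$. The divisor $n(K_X+B)-\Div(\varphi)$ has no horizontal component and is $\Q$-linearly equivalent to a pullback. A function with trivial divisor on the generic fibre belongs to $K(Y)^*$. It follows that
\[
 n(K_X+B)-\Div(\varphi)=nf^*L
\]
for a $\Q$-Cartier divisor $L$ on $Y$. We use this $L$ to define $M_Y$; the asserted linear equivalence then holds. For every $P$ we have $\varphi_P/\varphi\in K(Y)^*$, and \eqref{eq:fibre} shows that its order along $P$ is the coefficient of $n(L+t_PP)$. This coefficient is therefore an integer. At the generic point of $P$,
\[
 nM_Y=n(L+t_PP)-n(K_Y+P),
\]
so $nM_Y$ is integral.
\end{proof}

\end{document}
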